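# Instantons and the Rokhlin invariant of a homology $S^1\times S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Furuta–Ohta conjecture: for every smooth 4-manifold with the $\mathbb Z[\mathbb Z]$-homology of $S^1\times S^3$, the invariant $\lambda_{FO}$ reduces mod 2 to the Rokhlin invariant. No further assumption is made on the fundamental group or on the cross-sections. Instantons of charge one provide a spin 4-manifold bounding a cross-section. We control its signature by regarding it as the reduction locus of an $SU(3)$ moduli space and blowing it up.

**Contents.** 0. Introduction. 1. General results. 2. The moduli space of charge one. 3. Universal families. 4. Index computations. 5. End of the proof.

## 0. Introduction

Casson's count of the $SU(2)$-representations of a homology 3-sphere determines its Rokhlin invariant [AM]. The corresponding problem in dimension four goes back to Furuta and Ohta [FO]. Casson's proof is an induction on a surgery presentation, and no such induction is available for 4-manifolds.

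Let $X$ be a *$\mathbb Z[\mathbb Z]$-homology $S^1\times S^3$*. This is a closed oriented smooth 4-manifold with the integral homology of $S^1\times S^3$, whose infinite cyclic cover $\tilde X$ has the integral homology of $S^3$. Let $Y\subset X$ be a hypersurface generating $H_3(X)$, and let $Z$ be a spin 4-manifold bounding its induced spin structure. The Rokhlin invariant $\rho(X)=\sigma(Z)/8 \bmod 2$ depends only on $X$. The invariant $\lambda_{FO}(X)$ is one quarter of the signed count of irreducible flat $SU(2)$-connections, taken after a small perturbation of the ASD equation. See [RS2] for both definitions.

**The Furuta–Ohta conjecture:** *$\lambda_{FO}(X)\equiv\rho(X)\pmod 2$ for every $\mathbb Z[\mathbb Z]$-homology $S^1\times S^3$.*

This is the main conjecture of the program of Ruberman and Saveliev [RS2]. The closest earlier results are the following.

**Theorem 0.1.**
1. *The conjecture holds for mapping tori of orientation preserving finite order diffeomorphisms of homology spheres* [RS1].
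2. *The Seiberg–Witten equations define an invariant $\lambda_{SW}(X)$ which lifts $\rho(X)$* [MRS].

Mrowka, Ruberman and Saveliev expect that $\lambda_{SW}=-\lambda_{FO}$, and [LRS] computes both invariants for a class of mapping tori. We do not address this equality. Taniguchi [Tan] used instantons on periodic ends to restrict the homology spheres that can occur as $Y$. Our result is:

**Theorem 0.2.** *The Furuta–Ohta conjecture is true.*

**Corollary 0.3.** *If $\rho(X)\neq0$, then $\pi_1(X)$ has an irreducible $SU(2)$-representation.*

The idea comes from Teleman's work on class VII surfaces [Te], which also have $b_1=1$ and $b^+=0$. He takes an instanton moduli space of small charge and blows up its circles of reductions. He then evaluates a Donaldson class on the resulting boundary, which forces a relation between the reduction loci. We apply this argument to $SU(3)$-instantons of charge one, whose reduction locus is itself an instanton moduli space. There are two steps.

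**Claim 1:** *The $SU(2)$-instantons of charge one which are centred on $Y$, and have trivial holonomy along a generating loop, form a spin 4-manifold $W$. Its boundary consists of $Y$ and one $\mathbb{RP}^3$ for each irreducible flat connection.*

**Claim 2:** *The Pontryagin number of $W$ is determined by its boundary, through a formula whose coefficients do not depend on $X$.*

Here is the reason for Claim 2, ignoring boundary terms. Let $m$ be the integral over $W$ of Donaldson's point class. The index theorem gives $p_1(W)=-\frac43m$. The normal deformations of $W$ in the $SU(3)$ moduli space form a virtual bundle $U$ of rank zero, with $ch_2(U)=\frac23m$. The cobordism argument shows that $ch_2(U)$ vanishes, so $m$ and $p_1(W)$ vanish too.

Most of the work goes into showing that the boundary terms are universal. Rokhlin's theorem then gives a congruence, whose coefficients we read off from examples.

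Section 1 contains preliminaries. Section 2 describes the ends of the moduli space, following Donaldson's methods [Do1], [Do2]. Section 3 proves Claim 1 and carries out the cobordism argument. Section 4 computes the boundary terms, using periodic ends as in [Ta], [MRS]. Section 5 concludes. Uhlenbeck's gauge fixing, compactness and removable singularity theorems are used throughout, as in [DK].

## 1. General results

### 1.1 Cross-sections and framings

Choose $\tau:X\to\mathbb R/\mathbb Z$ inducing an isomorphism on $H_1$, with $Y=\tau^{-1}(0)$ a connected regular level. Take a metric which is a product on a collar of $Y$ and is flat near a point $p\in Y$. Let $\gamma$ be a loop crossing the collar once, along the normal segment through $p$. Fix $x_0\in\gamma$ and balls $B\Subset B'$ around it, outside the collar. Let $\upsilon$ be a bump 4-form in $B$ of integral 1.

Since $X$ is spin and $\chi=\sigma=0$, it is parallelizable. Maps $X\to S^3$ realize every degree on $Y$. Hence there is an orthonormal framing $\varphi$ whose first vector is normal to $Y$. We take it parallel near $p$.

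A lift of $Y$ cuts $\tilde X$ into halves $\tilde X^\pm$. Put $\beta_i=b_i(\tilde X^+)$ for $i=1,2$. Choose $Z$ simply connected, and form the spin manifolds
$$Z_+^\infty=\tilde X^-\cup Z,\qquad Z_-^\infty=(-Z)\cup\tilde X^+,\qquad Z_l=(-Z)\cup\tilde X_{[-l,l]}\cup Z .$$

**Lemma 1.1.** *For large $l$, the intersection form of $Z_l$ is the orthogonal sum of two even unimodular forms $Q_\pm$, carried by the two sides of $Y$. The form $Q_+$ has signature $\sigma(Z)$ and rank $\chi(Z)-1+\beta_1-\beta_2$. Moreover*
$$p_1(Z,\varphi)-3\sigma(Z)=2(1+\beta_1+\beta_2)+4k,\qquad k\in\mathbb Z,\tag{1}$$
*and every $k$ occurs for some choice of $\varphi$.*

**Proof:** Mayer–Vietoris gives $H_i(Y)=H_i(\tilde X^-)\oplus H_i(\tilde X^+)$ for $i=1,2$. It follows that $H_1(Z_l;\mathbb Z)=0$, and that $Z^\infty_\pm$ have rational homology only in degrees 0 and 2. Euler characteristics then give
$$b_2(Z_+^\infty)=\chi(Z)-1+\beta_1-\beta_2,\qquad b_2(Z_l)=b_2(Z_-^\infty)+b_2(Z_+^\infty).$$

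The groups $H_1$ and $H_2$ of any compact piece of $\tilde X$ die in a larger piece. Applying this twice shows that $H^2(Z_l;\mathbb Z)\to H^2(Y;\mathbb Z)$ vanishes for large $l$. So the classes from the two sides span $H_2(Z_l)$, which gives the splitting. The two sides embed in $Z_\pm^\infty$, so $Q_\pm$ has rank at most $b_2(Z^\infty_\pm)$, and equality follows. The signature is given by Novikov additivity.

In particular $8\mid\sigma(Z)$ and $Q_+$ has even rank. The relative Euler number of $Z$ is $\chi(Z)$, and $2\chi(Z)+p_1(Z,\varphi)=-4c_2(S^+)$. This proves (1). Rotating $\varphi$ about its first vector, by a map $X\to S^3\to SO(3)$, changes $p_1$ by any multiple of 4. ∎

### 1.2 Excision

Write $D=(d^*,d^+)$, and $D_E$ for this operator twisted by a bundle with connection. A *stabilization* of $D_E:L^2_1\to L^2$ is obtained by adding finite dimensional summands to the source and target, and then adding a compact operator. On $\mathbb R^4$ we use the norm $\|\nabla a\|_{L^2}$, for which $D$ is invertible.

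We use excision in the following form (compare [Bu] and [DK, §7.1]). Suppose that $C_1\cup O_1$ and $C_2\cup O_2$ are manifolds with bundles, whose overlaps are identified. Let $\theta$ be a function on the overlap going from $0$ to $\pi/2$. Rotation through $\theta$ identifies pairs of sections on these manifolds with pairs of sections on $C_1\cup O_2$ and $C_2\cup O_1$. It intertwines the operators up to a compact commutator, of norm at most
$$C\min(\|d\theta\|_{L^4},\|d\theta\|_{L^\infty}).$$
We call this an *exchange*. The error is small when $\theta$ varies slowly along a long neck. It is also small when $\theta$ is logarithmic on an annulus $\lambda^{3/4}\le r\le\lambda^{1/2}$ with $\lambda$ small.

Let $\alpha$ be a connection on a closed 4-manifold, and let $I$ be a connection on $\mathbb R^4$ which is trivial outside a compact set. To *graft* $I$ at $y$ with scale $\lambda$, we cut off $\alpha$ in radial gauge so that it is trivial for $r\le\lambda^{1/2}$. We then insert the rescaled $I$.

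**Lemma 1.2.** *Invertible stabilizations of $D_\alpha$ and $D_I$ give, for small $\lambda$, an invertible stabilization for the graft. Its inverse is bounded in terms of the two given inverses and the local geometry. This holds uniformly in compact families, and also for twisted Dirac operators.*

**Proof:** Transfer the added terms by cut-off functions. An exchange turns the sum of the grafted operator and the untwisted operator on $\mathbb R^4$ into the sum of the two given operators. The errors come from $d\theta$, from the metric, and from cutting off $\alpha$ and the compact terms. All tend to zero with $\lambda$. ∎

### 1.3 A periodic operator

Lift $\upsilon$ to $\tilde X$. Its difference with the next translate is the differential of a compactly supported 3-form. Integration against the translates of these two forms defines a chain map $(\ell,\ell')$ from $\Omega^0\to\Omega^1\to\Omega^+$ to the cochain complex $\partial:C^0\to C^1$ of the line with vertex set $\mathbb Z$. The mapping cone gives the periodic operator
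$$\hat D(a,v)=(d^*a+\ell^*v,\ d^+a,\ \ell'a-\partial v).$$
On $Z_\pm^\infty$ and $Z_l$ we define $\hat D$ using the part of the line that lies in the periodic region. The added terms have finite range, so exchanges along long necks still have small error.

**Lemma 1.3.**
1. *$\hat D$ is invertible on $\tilde X$. It is also invertible, with a uniform bound, on all finite cyclic covers $X_q$ twisted by unitary flat bundles pulled back from the circle.*
2. *On $Z_\pm^\infty$ it is injective, with cokernel of dimension $b^+(Q_\pm)$. Adding spaces of these dimensions near the two caps makes $\hat D$ uniformly invertible on $Z_l$ for large $l$.*

**Proof:** 1. For such a flat bundle on $X$, the twisted $H^2$ vanishes, while $H^0$ and $H^1$ are those of the circle. So the cone is acyclic. Compactness of $U(1)$ gives a uniform bound, and the Fourier transform gives the statements on covers.

2. The operator is Fredholm by 1. Let $(a,v)$ lie in its kernel. Stokes' theorem gives $da=0$, so $a=d\eta$, and we may normalize $\ell\eta=v$. The Poincaré inequality gives $\eta\in L^2$. Pairing the first equation with $\eta$ now gives $(a,v)=0$.

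If $\omega$ is closed and compactly supported with $\int\omega^2>0$, then $\omega^+\notin\operatorname{im}d^+$, again by Stokes. So the cokernel has dimension at least $b^+(Q_\pm)$. Exchange $Z_-^\infty\sqcup Z_+^\infty$ with $Z_l\sqcup\tilde X$. The two indices add up to $-b^+(Z_l)$, so both inequalities are equalities. The same exchange gives the last statement. ∎

### 1.4 Flat connections and their perturbations

Let $\mathcal B_j$ be the Hilbert manifold of $L^2_3$ connections with group $SU(3)$ and $c_2=j$, framed at $x_0$, modulo gauge. The group $K=PU(3)$ acts by changing the frame.

**Orientations.** The operator $D$ is the Dirac operator twisted by $S^+$. Replace the connection on this twisting factor by the flat one given by $\varphi$. This deforms $D_E$, for every real bundle $E$, to a quaternionic linear operator. So all our determinant lines are trivial, and the configuration spaces carrying them are connected.

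For $c_2=0$ and the groups $SU(3)$ and $U(2)$, the framed abelian flat connections form a copy of the group. We normalize by a fixed orientation of that group, and pass to $c_2=1$ by Lemma 1.2. Along the reducible connections the two orientations agree up to a universal sign, because the normal directions are complex.

**Perturbations.** Suppose $\|F_A\|_{L^2(B')}$ is small. The Neumann Laplacian of $A$ on the rank 3 bundle over $B$ then has three small eigenvalues, separated from the rest. Let $s$ be a basis of the corresponding space, orthonormal for the measure $\upsilon$. As an element of $L^2_1$, it can be chosen locally to depend smoothly on $A\in L^4$. Near flat connections on $B$, evaluation at $x_0$ identifies such bases, up to scalars, with framings. We use them as framings there.

Choose finitely many families of loops $q_j:[0,1]\times B\to X$, where each $q_j(t,\cdot)$ is an embedding, equal to the inclusion for $t=0,1$. With bump forms $\upsilon_j$, put
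$$\Psi_j(A,s)=\int_B s^*\operatorname{hol}_{q_j}(A)\,s\ \upsilon_j\in\mathfrak{gl}_3 .$$
Let $\Xi=\Xi_0\otimes\mathfrak{su}(3)$, with $\Xi_0\subset C_c^\infty(B,\Lambda^+)$ finite dimensional. Given a small equivariant map $\Theta$ with values in $\Xi$, consider the equation
$$F_A^+=\mathfrak p(A):=\big(s\,\Theta(\Psi)\,s^*\big)_0 ,\tag{2}$$
where the subscript denotes the trace-free part. The right side is independent of $s$. We extend it to all $A$ by a cut-off function of $\|F_A\|_{L^2(B')}$.

The first two derivatives of the holonomy are bounded in $L^2(B)$ by $C\|a\|_{L^2}$ and $C\|a\|_{L^4}^2$, as one sees by integrating along the loops (compare [Kr]). Hence, where the cut-off equals 1, the map $\mathfrak p:L^4\to L^2$ has a uniformly bounded and uniformly Lipschitz derivative.

Only a set of loops of small measure meets a small ball. So grafting outside $B'$ changes $\mathfrak p$ and its derivative by $o(1)$. Uhlenbeck compactness holds for (2), because $\mathfrak p$ is supported in $B$ and vanishes unless the curvature is small on $B'$.

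Let $L_\zeta$ be the flat line bundle with holonomy $\zeta\in U(1)$.

**Proposition 1.4.** *For suitable arbitrarily small $\Theta$, the solutions of (2) in $\mathcal B_0$ are regular and form a closed $K$-manifold $\mathcal R$. Its components are:*

(a) *the abelian flat connections, a copy of $SU(3)$ near which $\mathfrak p=0$;*

(b) *the $K$-orbits of finitely many circles $(\alpha\otimes L_\zeta)\oplus L_\zeta^{-2}$, with $\alpha$ an irreducible $SU(2)$-connection;*

(c) *finitely many free $K$-orbits.*

*The signed number $n$ of circles equals $\pm2\lambda_{FO}(X)$.*

**Proof:** The abelian flat connections are regular by Lemma 1.3, so they are isolated from the others. The others are either irreducible or of the form $E\oplus\det E^{-1}$ with $E$ irreducible. Twisting $E$ by flat line bundles is a free action. Otherwise $E$ would split on the double cover, the perfect group $\pi_1(\tilde X)$ would act trivially, and $E$ would be abelian.

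By unique continuation and compactness, we can choose $\Xi$ to map onto $\operatorname{coker}d^+_\alpha$ for all flat $\alpha$. Near the flat connections, the pairs $(\alpha,\xi)$ with $F^+_\alpha=(s\xi s^*)_0$ then form a finite dimensional $K$-manifold $\mathcal R^e$. Based holonomies separate points and tangent vectors of $\mathcal B_0$. So, for enough loops, $\Psi$ embeds a neighbourhood of the flat set in $\mathcal R^e$. Equation (2) becomes $\xi=\Theta\circ\Psi$, whose right side is an arbitrary small equivariant function. We keep it zero near (a).

For an $SU(2)$-connection, $s$ is pointwise a multiple of a unitary matrix on the rank 2 summand. So the $SU(2)$-solutions with $\xi\in\Xi_0\otimes\mathfrak{su}(2)$ lie in $\mathcal R^e$. Since $b^+(X)=0$, the central component of $\xi$ vanishes transversally on the reducible locus. By a dimension count, its zeros are the flat twists of these solutions.

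First perturb the $\mathfrak{su}(2)$-component generically and invariantly under twisting. The zeros form circles, each containing two $SU(2)$-connections of equal sign, at $\zeta=\pm1$. Their total count is the Euler number of $F^+$ around the irreducible flat $SU(2)$-connections, which is $\pm4\lambda_{FO}(X)$.

The normal derivative along each circle is complex linear of index zero. Singular maps have real codimension two, so it can be made invertible. The remaining zeros lie where $K$ acts freely, and a generic perturbation makes them regular. ∎

## 2. The moduli space of charge one

### 2.1 The end of the moduli space

Let $I$ be the standard $SU(2)$-instanton on $\mathbb R^4$. Let $O$ be the 7-manifold of homomorphisms $\iota:SU(2)\to SU(3)$ conjugate to the standard one.

Up to translation and dilation, every $SU(3)$-instanton of charge one on $\mathbb R^4$ is some $\iota(I)$. Its deformation operator is onto, with 12-dimensional kernel [AHS]. The kernel is spanned by the five translation and dilation modes and by the forms $d_I\hat e$. Here $\hat e=e+O(r^{-2})$ is the harmonic section with limit $e\in\mathfrak{su}(3)$, and these forms give $T_\iota O$.

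A concentrated connection has a centre $y$ and a scale $\lambda$, which are smooth gauge invariant functions [Do1]. They are defined by five equations $\Phi_{y,\lambda}(A)=0$, prescribing the integrals of $|F_A|^2$ against test functions of scale $\lambda$. The linearization $\Phi'$ is an isomorphism on the five modes.

Let $\mathcal M_{y,\lambda}\subset\mathcal B_1$ consist of the solutions of (2) with given centre and scale. Let $\mathcal U_y$ be the $O$-bundle over $\mathcal R$ of pairs $u=(\alpha,\iota)$, with $\iota$ acting on the fibre at $y$. Cut off $I$, equivariantly under rotations, at a large radius $N$. Let $A_u$ be its graft into $\alpha$ by means of $\iota$.

**Proposition 2.1.** *Let $N$ be large, $\lambda$ small, and $y$ near $Y$. There is a $K$-equivariant diffeomorphism*
$$\mathcal U_y\to\mathcal M_{y,\lambda},\qquad u\mapsto A_u+b_u,$$
*depending smoothly on $y$, with $b_u$ small in $L^2_1$. These solutions are regular, and (centre, scale) is a submersion there. The resulting description of the tangent spaces is canonically homotopic to the one given by Lemma 1.2.*

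**Proof:** We write $\varepsilon$ for quantities which become small on taking first $N$ large and then $\lambda$ small.

*Step 1. Existence.* A deformation is a pair $b=(a,v)$, where $v\in\mathfrak{su}(3)$ changes the frame. A gauge parameter $\eta$ changes the frame by $\ell\eta=\int(s^*\eta s)_0\,\upsilon$. Put $G_ub=d^*_{A_u}a+\ell^*v$.

The Kato, Sobolev and Poincaré inequalities give $\|\eta\|_{L^4}\le C(\|d_{A_u}\eta\|_{L^2}+|\ell\eta|)$. Let $A=A_u+b$ with $b$ small, and let $\eta\cdot A$ denote the infinitesimal action. Pairing with $\eta$ gives
$$\|d_A\eta\|_{L^2}+\|\eta\|_{L^4}\le C\|G_u(\eta\cdot A)\|_{L^{4/3}} .\tag{3}$$
So $\ker G_u$ is a complement to the gauge orbit.

Choose functionals $\pi_u$ with values in $T_\alpha\mathcal R\oplus T_\iota O$ which restrict to the identity on these two spaces of zero modes. We take the first cut off near $y$ and the second supported at scale $\lambda$. By Lemma 1.2, the operator
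$$(G_u,\ d^+_{A_u}-\mathfrak p',\ \Phi',\ \pi_u)\tag{4}$$
has a uniformly bounded inverse.

The connection $A_u$ satisfies (2) and $\Phi=0$ up to $\varepsilon$, and the nonlinear terms satisfy uniform quadratic estimates in $L^2_1$. The contraction principle gives a unique small solution $b_u$ in $S_u=\ker G_u\cap\ker\pi_u$, of norm at most $\varepsilon$. The operator (4) remains invertible at this solution, which gives regularity and the submersion statement.

*Step 2. The derivative.* Give $\dot u=(\dot\alpha,\dot\iota)$ the norm $|\dot\alpha|+\lambda|\dot\iota|$. For this norm, $\pi_u$ is uniformly bounded on $L^2$. The variation of $A_u$ is represented by a cut-off zero mode $w$, and
$$\|w\|_{L^2}\le C|\dot u|,\qquad\|G_uw\|_{L^{4/3}}\le\varepsilon|\dot u|,\qquad|\pi_uw-\dot u|\le\varepsilon|\dot u| .$$
The middle norm is $O(\lambda)|\dot\alpha|$ in the first direction, and $(O(N^{-1})+o(1))\lambda|\dot\iota|$ in the second.

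Consider the map $(u,b)\mapsto A_u+b$ for small $b\in S_u$. Differentiate the equations $G_ub=0$ and $\pi_ub=0$, using $\|[w,a]\|_{L^{4/3}}\le C\|w\|_{L^2}\|a\|_{L^4}$. This shows that the image of a tangent vector $(\dot u,\dot b)$ also satisfies the last two estimates. By (3), its projection to $\ker G_u$ along the orbit still satisfies the last one.

The derivative is therefore injective. It has index zero, so the map is a local diffeomorphism. The same estimate gives a linear homotopy between the two descriptions of the tangent space.

*Step 3. Surjectivity.* Take solutions whose scales tend to zero. A subsequence converges to some $\alpha\in\mathcal R$ away from the centre, and to a standard instanton after rescaling. The identity $\|F\|^2=8\pi^2+2\|F^+\|^2$ shows that no energy remains on the neck.

Patching Uhlenbeck gauges on the dyadic annuli gives a gauge on the neck whose $L^2_1$ norm is bounded by the $L^2$ norm of the curvature there. The constant gauge transformation relating its two ends is absorbed in $\iota$. So each solution of small scale has the form $A_u+b$ with $\|b\|\le\varepsilon$.

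Along the path $A_u+tb$, the errors in (2) and in $\Phi=0$ are at most $\varepsilon$. Consider those $t$ for which this connection is gauge equivalent to some $A_{u'}+b'$, with $b'\in S_{u'}$ in a fixed small ball. The inverse of (4) gives $\|b'\|\le C(\varepsilon+\|b'\|^2)$, so $b'$ stays well inside the ball. This set of $t$ is open by Step 2. It is closed by compactness of $\mathcal U_y$ and elliptic regularity. At $t=1$, uniqueness gives $b'=b_{u'}$.

*Step 4. Injectivity.* Our map is now a finite covering of closed oriented manifolds. Suppose $u$ and $u'$ have the same image. Then $\alpha$ and $\alpha'$ are close, because $\Psi$ embeds $\mathcal R$.

Let $g$ be the gauge transformation between the two solutions. Write it in the radial gauges of $\alpha$ and $\alpha'$, on an annulus reaching from the edge of the grafted instanton to a small fixed radius. The two Coulomb conditions give
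$$|\Delta g|\le C(1+|a|^2+|a'|^2).$$
Cut off $g$ to its mean values on the first and last dyadic annuli, and apply Green's formula at $y$. Hardy's inequality $\int|a|^2r^{-2}\le C\|a\|^2_{L^2_1}$ shows that the two mean values are close. Hence $\iota$ and $\iota'$ are close.

The fibres of the covering thus have arbitrarily small diameter. Their centres of mass define a left homotopy inverse, so the covering has degree one. ∎

### 2.2 Cutting down

Lift $\tau$ to $(0,1)$ on $X\setminus Y$, and put
$$\vartheta_0(A)=CS(A|_Y)+\int_{X\setminus Y}\tau\,c_2(A)\in\mathbb R/\mathbb Z .$$
The sign of $CS$ is chosen so that the result does not depend on the level at which we cut. This function represents the Donaldson class $c_2/[Y]$.

When a bubble forms at $x$ with limit $\alpha$, the function tends to $\tau(x)+\vartheta_0(\alpha)$. It takes finitely many values on flat connections, and $\mathfrak p$ is small. So $\vartheta_0-\tau(\text{centre})$ lifts to $\mathbb R$ near the concentrated solutions. We may therefore deform $\vartheta_0$ to a function $\vartheta$ which equals $\tau(\text{centre})$ there.

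Impose $\vartheta=0$, and remove the solutions of scale less than a fixed small $\lambda$. The remaining space is compact, with boundary $\bigcup_{y\in Y}\mathcal U_y$.

On this boundary, the holonomy along $\gamma$ is equivariantly homotopic to that of $A_u$. The holonomy of the cut-off instanton along parallel lines is a compactly supported map $\mathbb R^3\to SU(2)$ of degree $\pm1$. So the holonomy is homotopic to
$$H(\alpha,y,\iota)=H_0(\alpha)\,\iota(f(y))^{-1}.$$
Here $\iota$ is transported to $x_0$ along $\gamma$. The map $f:Y\to SU(2)$ is the rescaling of a fixed map, which is $1$ outside a ball around $p$ and takes the open ball diffeomorphically onto $SU(2)\setminus\{1\}$. For $H_0$ we may take any map equivariantly homotopic to the holonomy of $\alpha$. We choose:

- on (a), the holonomy itself;
- on the circles (b), $\operatorname{diag}(i\zeta,-i\zeta,\zeta^{-2})$;
- on (c), the central element $e^{2\pi i/3}$.

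Extend $H$ to an equivariant map homotopic to the holonomy, and impose $H=1$. The resulting problem has index $20-1-8=11$, or 3 modulo $K$.

**Proposition 2.2.** *The equation $H=1$ is transverse on the boundary. Modulo $K$, its boundary solutions consist of:*

- *one copy of $Y$, made of reducible connections;*
- *for each circle, two copies of $\mathbb{RP}^3$ made of reducible connections, and two copies of $S^2$ made of irreducible ones.*

**Proof:** On (a) the equation determines $\alpha$, transversally, from $(y,\iota)$. Elsewhere it requires $H_0(\alpha)$ to have the eigenvalue 1. This excludes (c), and forces $\zeta^4=1$ in (b).

In these four cases the eigenvalue 1 is simple. Hence $\iota$ acts on the orthogonal plane and ranges over a copy of $SO(3)$, and $y$ is determined by $\iota$. For $\zeta=\pm1$, the stabilizer of the circle fixes $\iota$, which gives $\mathbb{RP}^3$. For $\zeta=\pm i$ it acts freely, which gives $S^2$.

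Variations of $y$ cover $\iota(\mathfrak{su}(2))$. Variations of $\iota$ cover the four off-diagonal directions. The variation of $\zeta$ covers the remaining direction. ∎

The equation on (b) does not involve $X$. The pieces it produces have fixed orientations, multiplied by the sign of the circle.

Since $H^2(X)=0$, a bundle of charge one is not a sum of line bundles. So the stabilizers in $K$ are trivial or circles. Cover the cokernels along the compact solution set by a $K$-bundle of finite rank. This replaces the problem by an equivariant section of a vector bundle over a finite dimensional $K$-manifold.

Perturb the section, away from the boundary, to be transverse within the reducible locus. Its reducible zeros modulo $K$ form a compact oriented 4-manifold $W$. The boundary of $W$ consists of $Y$ and the copies of $\mathbb{RP}^3$.

**Notation.** We write $a\doteq b$ if
$$a-b=c_0+c_1n+c_2\beta_1+c_3\beta_2+c_4k,$$
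with real constants $c_i$ which depend only on the local models on $\mathbb R^4$, and not on $X$, $Y$, $Z$ or $\varphi$. The same models serve for any finite list of manifolds, on taking $N$ large enough for all of them.

## 3. Universal families

### 3.1 The family over $W$

The framed solutions fixed by $\operatorname{diag}(z,z,z^{-2})$ form an $SO(3)$-bundle $\tilde W\to W$. Over $\tilde W\times X$ the universal bundle splits as $\tilde{\mathbb E}\oplus\mathbb L$.

The line bundle $\mathbb L$ descends to $W\times X$. It is topologically trivial, because its holonomy along $\gamma$ is null-homotopic as a function on $W$. So we may regard $\tilde{\mathbb E}$ as a family of $SU(2)$-bundles.

The real Dirac operator coupled to such a bundle has index $-1$. Hence $-1\in SU(2)$ acts as $-1$ on its determinant line. The tensor product of $\tilde{\mathbb E}$ with this line descends to an $SU(2)$-bundle $\mathbb E\to W\times X$.

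For a representation $V$ of $SU(2)$, let $\operatorname{Ind}V$ be the index bundle of $D$ twisted by $V(\mathbb E)$. Let $U$ be the index bundle of the problem normal to $W$, and put $\mathbb E_0=\mathbb E|_{W\times x_0}$. The framing and the condition $H=1$ contribute opposite terms, and dividing by $K$ removes the orbit directions. Thus
$$TW=\operatorname{Ind}\mathfrak u(2)-\mathfrak{su}(\mathbb E_0)-\mathbb R,\qquad U=\operatorname{Ind}\mathbb C^2-\mathbb E_0 .\tag{5}$$
In particular $U$ has rank zero.

**Proposition 3.1.** *$W$ has a spin structure which restricts to that of $\varphi$ on $Y$. On each $\mathbb{RP}^3$ it restricts to a structure determined by the local model.*

**Proof:** The first term in (5) is quaternionic by §1.4, and $\mathfrak{su}(\mathbb E_0)$ is spin. This defines the spin structure.

Spin structures on $Y$ can be compared on loops avoiding the ball around $p$. Along such a loop $\alpha$ is trivial, and the instanton is constant in the frame $\varphi$. Apply Lemma 1.2 to the Dirac operator, and to the deformation from $D$ to the quaternionic operator. All the stabilizing spaces can be taken constant along the loop. So the determinant line is trivial there, and the two spin structures agree.

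On $\mathbb{RP}^3$ the connection $\alpha$ is fixed. The same argument shows that only the model family on $\mathbb R^4$ contributes. ∎

We deform the boundary family linearly to the grafts $A_u$. On $Y$ it then has the following description. Start with the trivial bundle, graft the instanton at $y$ in the frame $\varphi$, and reglue by $f(y)$ along a parallel copy $Y'$ on the negative side of $Y$. We call the last operation the *jump*.

A *marking* of a family over a closed 3-manifold is an invertible stabilization whose added summands are flat bundles. The operators (4) mark the boundary families. On $Y$ their background part may be taken to be $\hat D$, because the last component of $\hat D$ is the derivative of the holonomy.

Relative characteristic numbers are Chern–Weil integrals for connections with the given flat boundary values. For $TW$ we use $\varphi$ on $Y$ and a fixed framing on $\mathbb{RP}^3$. For $U$ we use the trivialization given by transversality. Put
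$$m=\int_Wc_2(\mathbb E_0),\qquad i(V)=ch_2(\operatorname{Ind}V)[W,\partial W],$$
where real representations are complexified.

**Proposition 3.2.** $\ p_1(TW)\doteq i(\mathfrak u(2))+4m\ $ *and* $\ ch_2(U)\doteq i(\mathbb C^2)+m$.

**Proof:** We compare the boundary structures on the two sides of (5). Passing from $G_u$ to the usual Coulomb condition changes no relative class, since (3) holds along the linear path between them.

By Proposition 2.1, the marking identifies the framed kernel with the tangent space to the parameters $(\alpha,y,\lambda,\iota)$. The comparison is therefore given by the derivatives of the $K$-action and of the model map $H$. On each $\mathbb{RP}^3$ these are fixed, so they contribute a constant times the sign of the circle. On $Y$ they are constant in the frame $\varphi$ outside the ball around $p$, and are determined by $f$ inside it. So $Y$ contributes a constant. ∎

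### 3.2 Blowing up the reduction locus

The next argument follows the method of [Te, §§1.4.2–1.4.3].

**Proposition 3.3.** $\ ch_2(U)\doteq0$.

**Proof:** In the finite dimensional model, write $U=\nu-\nu'$. Here $\nu$ is the normal bundle of the reducible locus, and $\nu'$ is the part of the target on which the stabilizer acts nontrivially.

Introduce polar coordinates in $\nu$, and divide the $\nu'$-component of the section by the radius. The group $K$ acts freely on this blow-up. After a generic perturbation, the zeros modulo $K$ form a compact oriented 3-manifold.

Its boundary consists of the spheres of Proposition 2.2 and a closed surface $\Sigma\subset\mathbb P(\nu)|_W$. The surface is the zero set of a section of $\nu'\otimes\mathcal O(1)$, which by transversality does not vanish over $\partial W$. With $h=c_1(\mathcal O(1))$, integration over the fibres gives
$$\langle h,\Sigma\rangle=c_2(\nu'-\nu)[W,\partial W]=ch_2(U).$$
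The last equality holds because $U$ is quaternionic, so that $c_1(U)$ vanishes rationally.

The universal $PU(3)$-bundle has a rational class $c_3$, and $c_3/[X]$ has degree two on our 3-manifold. Over $\Sigma\times X$ this bundle is the projectivization of $(\mathbb E\otimes\mathcal O(\pm1))\oplus\mathbb C$. Hence $c_3/[X]=\pm\frac23h$ on $\Sigma$.

On each sphere the summands of $\alpha$ are topologically trivial along $X$, so the value of $c_3/[X]$ is determined by the local model. The sum of the values over all boundary components is zero, which proves the proposition. ∎

## 4. Index computations

Let $c$ be the second Chern form of $\mathbb E$, and put $J=\int_{W\times X}c^2$.

### 4.1 The boundary term of the index theorem

For a family $\mathfrak E$ with closed base and closed fibre $M$, the families index theorem [AS] gives
$$ch(\operatorname{Ind}D_{\mathfrak E})=-\int_Mch(\mathfrak E)\,(2+\kappa),$$
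where $\kappa$ is a 4-form of integral $\frac12(\chi+\sigma)(M)$. We take $\kappa=\frac12(e+\frac13p_1)$, computed from a metric connection which is the flat connection of $\varphi$ on the periodic part. So $\kappa=0$ on $X$ and on $X_q$.

Let $\mathfrak E$ be a marked family over a closed oriented 3-manifold $S$. Call it *rationally constant* if its class in $K(S\times M)\otimes\mathbb Q$ is pulled back from $M$. A multiple of it then extends stably over any $W'$ with boundary $S$. Define
$$\eta(\mathfrak E)=ch_2(\operatorname{Ind})[W',S]+\int_{W'\times M}ch(\mathfrak E)(2+\kappa),$$
divided by that multiple. The index theorem shows that $\eta$ does not depend on $W'$ or on the extension. It is additive under direct sums.

Our boundary families are rationally constant. For $\mathbb{RP}^3$ this holds because the family varies only in a ball. For $Y$, the only possible obstruction is the component of $c$ in $H^3(Y)\otimes H^1(X)$, and it vanishes because the holonomy along $\gamma$ is null-homotopic. Therefore
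$$i(V)=-2\int_{W\times X}ch_4(V(\mathbb E))+\sum_{S\subset\partial W}\eta(S;V).\tag{6}$$

Consider a component $\mathbb{RP}^3$. Outside a ball, its family is the fixed connection $V(\alpha)$ tensored with a flat line bundle on the base. After taking a multiple, extend this line bundle and the model family on $\mathbb R^4$ over a fixed $W'$. Lemma 1.2 computes the index of the extension on $\mathbb R^4$. The background contributes to neither term of $\eta$, since its index and its Chern number vanish. So these components together contribute a universal multiple of $n$.

### 4.2 The contribution of $Y$

**Proposition 4.1.** $\ \eta(Y;V)\doteq0$.

**Proof:** Let $\mathfrak E$ be the family on $Y\times X$. Let $\xi$ be the family on $Y\times\tilde X$ with one instanton and one jump, trivialized at both ends. The groups $H^*_c(\tilde X)$ lie in degrees 1 and 4. So $\xi$ is rationally constant with compact support, for the same reason as $\mathfrak E$. It can be transplanted to $X_q$ and to $Z_l$ for large $q$ and $l$. It is marked there by Lemmas 1.2 and 1.3.

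*Step 1. $\eta_X(\mathfrak E)=\eta_{X_q}(\xi)$.* The marking of $\mathfrak E\otimes L_z$ is invertible for all $z\in U(1)$, so its invariant does not depend on $z$. Decomposing under the deck group shows that the pull-back of $\mathfrak E$ to $X_q$ has invariant $q\,\eta_X(\mathfrak E)$.

This pull-back has $q$ instantons and $q$ jumps. Add trivial summands, and make three changes.

1. Move each instanton to a summand of its own, by an exchange on a small annulus.
2. Rotate each jump into a summand of its own. This is a homotopy through unitary flat bundles, so the operators stay invertible by Lemma 1.3.
3. Exchange each instanton back into the summand of the corresponding jump.

The result is the direct sum of the $q$ translates of $\xi$, and the markings correspond up to homotopy.

The Chern–Weil terms of these changes vanish. In an exchange, the curvature of the linear homotopy is a multiple of $dt\wedge d\theta$, whose square is zero. In the rotation of a jump, the connection is pulled back from $[0,1]\times Y\times\mathbb R$, so $ch_4=0$. Hence $q\,\eta_X(\mathfrak E)=q\,\eta_{X_q}(\xi)$.

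*Step 2. $\eta_{X_q}(\xi)=\eta_{Z_l}(\xi)$.* Choose a compactly supported extension of a multiple of $\xi$. Take $q$ and $l$ large compared with its support. An exchange along the two long necks identifies the two relative index classes, up to trivial families. It respects the markings, because their inverses are uniformly bounded. The two integrals are identical.

*Step 3. The instanton on $Z_l$.* One more exchange splits $\xi$ into an instanton and a jump. On $Z_l$ the jump is isomorphic to a trivial family, so each of the two is rationally constant.

Extend the instanton family over $W'=\tilde X_{[0,l]}\cup Z$. At $z\in W'$, graft the instanton at $z$ into the trivial bundle with fibre $S^+_z$. By Lemma 1.2, the index bundle is the sum of $\operatorname{ind}(D)\cdot V(S^+)$ and a bundle of zero modes associated with $TW'$.

In the definition of $\eta$, the first summand cancels the term $\int\kappa\cdot\int ch_2(V(S^+))$. What remains is $a\,e(Z,\varphi)+b\,p_1(Z,\varphi)$ with universal $a$ and $b$, because the construction is equivariant under rotations. Apply the same construction with base and fibre equal to a closed spin manifold. The expression then vanishes by the index theorem. The cases $S^4$ and $K3$ give $a=b=0$.

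*Step 4. The jump on $Z_l$.* Extend this family by a bundle $\mathfrak V$ pulled back from $W'$. It has two boundary trivializations, used on the two sides of the jump, and they differ by $V(f)$. Choose $\mathfrak V$ with relative $ch_2$ equal to zero for the left one. For the right one it is then a universal constant $c_V$. The connection may be taken from $W'\times\mathbb R$, so $ch_4=0$.

The stabilized operator of Lemma 1.3, tensored with $\mathfrak V$, is invertible over all of $W'$. So the relative index comes only from the added summands to the right of the jump. Their net number is $b^+(Q_+)+c'$, where the constant $c'$ counts vertices minus edges. Thus
$$\eta(Y;V)=c_V\Big(\int_Z\kappa-b^+(Q_+)-c'\Big).$$
By Lemma 1.1,
$$\int_Z\kappa-b^+(Q_+)=\tfrac16\big(p_1(Z,\varphi)-3\sigma(Z)\big)+\tfrac12(1-\beta_1+\beta_2).$$
The proposition follows from (1). ∎

Now $ch_4(\mathbb E)=\frac1{12}c^2$ and $ch_4(\mathfrak u(\mathbb E))=\frac43c^2$. So (6) becomes
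$$i(\mathbb C^2)\doteq-\tfrac16J,\qquad i(\mathfrak u(2))\doteq-\tfrac83J.\tag{7}$$

### 4.3 The square of the Chern class

**Proposition 4.2.** $\ J\doteq2m$.

**Proof:** Put $c'=c-c_2(\mathbb E_0)-\upsilon$. Then $J=2m+\int c'^2$. The classes $c/[\gamma]$ and $c/[Y]$ vanish on $W$, by the conditions $H=1$ and $\vartheta=0$. Since $H^2(X)=0$, it follows that $c'=d\psi$. Hence
$$J-2m=\int_{\partial W\times X}\psi\wedge c' .$$
On each boundary component we may replace $\psi$ by any primitive of $c'$.

On $\mathbb{RP}^3\times X$, write $c'$ as an exact model form supported in a ball around $p$, plus an exact form pulled back from $X$. The integral then depends only on the model. These components contribute a universal multiple of $n$.

On $Y\times X$ we have $c'=\Delta+\omega\wedge\theta'-\upsilon$. Here $\Delta$ is a Thom form of the diagonal, defined using $\varphi$. The form $\omega$ is a 3-form on $Y$, and $\theta'$ is dual to $Y'$. By adding closed forms to $\psi$, arrange that $\psi\wedge\upsilon$ and $\psi\wedge\omega\wedge\theta'$ have integral zero.

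Push $\Delta$ along the first vector of $\varphi$ to a form $\Delta^+$ with disjoint support, lying over a parallel copy $Y^+$ of $Y$. Then $\Delta-\Delta^+=d\Gamma$, where $\Delta$ and $\Gamma$ are both pulled back from $\mathbb R^4$. So $\Delta\wedge\Gamma=0$, and the required integral equals $\int\psi\wedge\Delta^+$. This is the value of $[\psi]\in H^3(Y\times Y^+)$ on the diagonal.

The Künneth components of types $(3,0)$ and $(0,3)$ contribute constants, by our normalization and Stokes' theorem. The other two contribute, with universal signs, the traces of maps $P_i:H_i(Y)\to H_i(Y)$ for $i=1,2$. By Stokes again, $P_i(z)$ is obtained by pushing $z$ to $Y^+$, bounding it by a chain in $X$, and intersecting that chain with $Y$.

Write $H_i(Y)=K_+\oplus K_-$, where $K_\pm$ consists of the classes that die in $\tilde X^\pm$. Bound $z\in K_\pm$ by a chain in $\tilde X^\pm$, and intersect this chain with the next lift of $Y$. This defines an endomorphism $T_\pm$ of $K_\pm$, whose powers give the intersections with the later lifts. It is nilpotent, because the chain is compact. Up to universal signs,
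$$P_i|_{K_+}=T_++T_+^2+\cdots,\qquad P_i|_{K_-}=1+T_-+T_-^2+\cdots .$$
So $\operatorname{tr}P_i=\pm\dim K_-=\pm\beta_i$. ∎

## 5. End of the proof

Propositions 3.2, 3.3 and 4.2, together with (7), give
$$0\doteq ch_2(U)\doteq m-\tfrac16J\doteq\tfrac23m .$$
Hence $m\doteq0$, and
$$p_1(TW)\doteq4m-\tfrac83J\doteq0 .$$
This is Claim 2.

Each spin structure on $\mathbb{RP}^3$ bounds a disc bundle over $S^2$ of Euler number $2$ or $-2$. By Proposition 3.1 we can cap off $W$ with these disc bundles and with $\pm Z$, obtaining a closed spin manifold $\hat W$. The disc bundles contribute a universal multiple of $n$ to its Pontryagin number. The signature theorem and (1) give
$$3\sigma(\hat W)\doteq\pm p_1(Z,\varphi)\doteq\pm3\sigma(Z).$$
By Rokhlin's theorem, $16$ divides $\sigma(\hat W)$. So there are constants $c_i$ such that
$$\sigma(Z)-(c_0+c_1n+c_2\beta_1+c_3\beta_2+c_4k)\in16\,\mathbb Z .\tag{8}$$
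We use the same local models for $X$ and for the examples below, so the same constants apply to all of them.

For $S^1\times S^3$ we have $n=0$ and $\sigma(Z)\in16\mathbb Z$. Taking $Y=S^3$ with $k=0$ and $k=1$ gives $c_0,c_4\in16\mathbb Z$. Attaching a trivial 1-handle to $S^3$ on one side or the other gives cross-sections with $(\beta_1,\beta_2)=(1,0)$ and $(0,1)$. So $c_2,c_3\in16\mathbb Z$, and (8) reduces to
$$\sigma(Z)-c_1n\in16\,\mathbb Z .$$

For the product of $S^1$ with the Poincaré sphere we have $\sigma(Z)\equiv8\pmod{16}$. Here $\lambda_{FO}$ is Casson's invariant $\pm1$ [RS1], so $n=\pm2$. Therefore $2c_1=8j$ for an odd integer $j$.

For the given $X$ we have $n=\pm2\lambda_{FO}(X)$, and so
$$\tfrac18\sigma(Z)\mp j\,\lambda_{FO}(X)\in2\,\mathbb Z .$$
By Lemma 1.1, $\sigma(Z)/8$ is an integer. Both $2\lambda_{FO}(X)$ and $j\lambda_{FO}(X)$ are then integers, so $\lambda_{FO}(X)$ is an integer, with the same parity as $\sigma(Z)/8$. This proves Theorem 0.2. Corollary 0.3 follows, since $\lambda_{FO}(X)=0$ when there is no irreducible flat connection. ∎
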